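\documentclass[a4paper,11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{open}{Open Problem}

\newcommand{\df}[1]{\emph{#1}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tn}{tn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Planar Graphs Have Track Number at Most 38}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a \emph{track layout}, the vertices of a graph are split into linearly ordered independent sets, called tracks, so that the edges between any two tracks do not cross. The least possible number of tracks is the \emph{track number} of the graph.

We prove that $38$ tracks suffice for every planar graph; the best previous bound is $225$. The proof does not use the product structure theorem. It also shows that planar graphs have queue number at most $9$, improving on $33$. In addition, we reduce the upper bound on the track number from $25$ to $20$ for planar $3$-trees and from $15$ to $12$ for series-parallel graphs, and we raise the lower bound for planar graphs from $8$ to $10$.
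\end{abstract}

\section{Introduction}

A \df{track layout} places the vertices of a graph on several lines, the \df{tracks}, so that no edge stays within a track and the edges between two tracks never cross. The smallest number of tracks for which this is possible is the \df{track number}. The notion is due to Dujmovi\'c, Morin, and Wood~\cite{DMW05}. Much of the interest in it comes from three-dimensional graph drawing, since graphs of bounded track number have straight-line grid drawings of linear volume~\cite{DMW05,DPW04}.

A related model is the \df{queue layout}~\cite{HR92}. Here all vertices are put in one linear order, and the edges are split into \df{queues}, none of which contains two \df{nested} edges $(u,v)$ and $(x,y)$ with $u<x<y<v$. The \df{queue number} is the least number of queues needed. A class of graphs has bounded track number exactly when it has bounded queue number~\cite{DPW04}. Dujmovi\'c, Joret, Micek, Morin, Ueckerdt, and Wood~\cite{DJMMUW20} proved that planar graphs are such a class. Their tool is the product structure theorem, by which every planar graph is contained in the strong product of a planar $3$-tree, a path, and a triangle.

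The best bounds known so far all rest on that theorem. Pupyrev~\cite{Pup20} laid out planar $3$-trees on $25$ tracks and deduced the bound $3\cdot3\cdot25=225$ for planar graphs; he also gave a planar $3$-tree that needs $8$ tracks. Bekos, Da~Lozzo, Hlin\v{e}n\'y, and Kaufmann~\cite{BDHK26} recently extended the method to other classes, and they report $8$ and $225$ as the current bounds for planar graphs. For the queue number, the original bound is $49$~\cite{DJMMUW20}. A bound of $42$ was stated in~\cite{BGR23}; Pupyrev~\cite{Pup26} found a gap in its proof and established the bound $33$.

Our results on track layouts are listed in Table~\ref{table:tracks}. The main one is that every planar graph has a $38$-track layout (Section~\ref{sect:upper}). Instead of a product, we use a tree-partition in which every bag is a sequence of weakly leveled planar graphs and is attached to only one member of the sequence in its parent bag. The same decomposition gives a $9$-queue layout of every planar graph (Section~\ref{sect:queue}). Two independent arguments improve the upper bounds for planar $3$-trees and series-parallel graphs (Section~\ref{sect:tw}) and the lower bound for planar graphs (Section~\ref{sect:lower}). We do not determine the largest track number of a planar graph; this and other open problems are discussed in Section~\ref{sect:open}.

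\begin{table}[t]
\centering
\caption{Previous and new bounds on the track number}
\label{table:tracks}
\medskip
\begin{tabular}{lllll}
\toprule
& \multicolumn{2}{c}{Upper bound} & \multicolumn{2}{c}{Lower bound}\\
\cmidrule(lr){2-3}\cmidrule(lr){4-5}
Graph class & Old & New & Old & New\\
\midrule
series-parallel & $15$ \cite{GLM05} & $\mathbf{12}$ [Thm.~\ref{thm:tw}] & $7$ (see \cite{BDHK26}) & \\
planar $3$-tree & $25$ \cite{Pup20} & $\mathbf{20}$ [Thm.~\ref{thm:tw}] & $8$ \cite{Pup20} & $\mathbf{10}$ [Thm.~\ref{thm:lower}]\\
planar & $225$ \cite{Pup20} & $\mathbf{38}$ [Thm.~\ref{thm:main}] & $8$ \cite{Pup20} & $\mathbf{10}$ [Thm.~\ref{thm:lower}]\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}
\label{sect:prel}

This section fixes notation and states the known results that we use. For a set $X$ of vertices of a graph $G$, let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$, and let $\dist_X$ be the distance in the induced subgraph $G[X]$. A function $f\colon X\to\Z$ is \df{Lipschitz} if $|f(u)-f(v)|\le1$ for every edge $(u,v)$ of $G[X]$.

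\paragraph{Track Layouts}
Take a proper coloring of $G$ with at most $t$ colors and a linear order of every color class. The ordered classes are the \df{tracks}. Edges $(u,v)$ and $(u',v')$ form an \df{X-crossing} if $u<u'$ on one track and $v'<v$ on another. If there is no X-crossing, we have a \df{$t$-track layout}, and $\tn(G)$ denotes the least $t$ for which one exists. Neither the track number nor the queue number increases when we pass to a subgraph.

\paragraph{Treewidth and Tree-Partitions}
A \df{$k$-tree} is built from a $k$-clique by repeatedly adding a vertex whose neighborhood is a $k$-clique. The subgraphs of $k$-trees are the graphs of \df{treewidth} at most $k$; series-parallel graphs have treewidth at most $2$. A \df{tree-partition} of $G$ is a partition of $V(G)$ into \df{bags}, arranged as the nodes of a rooted tree, in which every edge either lies in one bag (an \df{intra-bag} edge) or joins a bag to its parent (an \df{inter-bag} edge).

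\begin{lemma}[Dujmovi\'c et al.~\cite{DMW05}]
\label{lm:tpart}
In a $k$-tree, the connected components of the layers of a breadth-first search are the bags of a tree-partition. Every bag induces a graph of treewidth at most $k-1$, and the neighbors of a non-root bag in its parent bag form a clique.
\end{lemma}

In a track layout, a sequence of cliques $C_1,C_2,\dots$ is \df{nicely ordered} if $u\le v$ whenever $u\in C_i$ and $v\in C_j$ share a track and $i<j$~\cite{DMW05}. The layout is \df{$c$-clique-colorable} if the maximal cliques of the graph can be split into $c$ nicely ordered sequences.

\begin{lemma}[Pupyrev~{\cite[Lemma~4]{Pup20}}]
\label{lm:base}
Trees have $2$-clique-colorable $3$-track layouts, and maximal outerplanar graphs have $2$-clique-colorable $5$-track layouts.
\end{lemma}

\paragraph{Planar $st$-Graphs}
A \df{planar $st$-graph} is a plane acyclic digraph, possibly with parallel arcs, that has exactly one source and exactly one sink, both on the outer face. We use three standard facts about such graphs; see~\cite{TT86} and~\cite[Section~4.2]{DETT99}. Every face is bounded by two directed paths with common ends, a left and a right one. The incoming arcs of a vertex are consecutive around it. Finally, if the outer face is split into a left and a right part and every dual arc is directed from left to right, then the dual is acyclic, with the two parts as its source and sink. These facts give the usual left-to-right sweep.

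\begin{lemma}
\label{lm:sweep}
A planar $st$-graph has an enumeration $\Phi_1,\dots,\Phi_m$ of its inner faces and directed source-to-sink paths $P_0,\dots,P_m$ such that
\begin{itemize}
\item every arc lies on some $P_j$;
\item for every vertex $v$, the set $I(v)=\{j: v\in P_j\}$ is a nonempty interval;
\item every vertex on the boundary of $\Phi_j$ lies on $P_{j-1}$ or on $P_j$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Phi_0,\dots,\Phi_{m+1}$ be a topological order of the dual. Let $P_j$ consist of the arcs whose left face has index at most $j$ and whose right face has index greater than $j$. Then $P_0$ is the left boundary of the graph, and $P_j$ arises from $P_{j-1}$ by replacing the left boundary of $\Phi_j$ with its right boundary. So all $P_j$ are source-to-sink paths, and the first and third claims hold. Every arc lies on an interval of paths. For consecutive incoming arcs of a vertex, the right face of one is the left face of the next, so their intervals are adjacent. This gives the second claim.
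\end{proof}

\section{Planar Graphs of Bounded Treewidth}
\label{sect:tw}

Pupyrev~\cite[Lemma~5]{Pup20} combines $c$-clique-colorable $t$-track layouts of the bags of a tree-partition into a layout with $(2c+1)t$ tracks. We follow his construction, but index the bags by elements of a free group instead of integers. Every free group has a linear order in which $g<g'$ implies $gx<g'x$ for all $x$~\cite{Neu49}. Group orders were used for a similar purpose by Louder and Wilton~\cite{LW17}.

\begin{lemma}
\label{lm:free}
Let $G$ have a tree-partition in which the neighbors of every non-root bag in its parent form a clique. Suppose that every bag induces a subgraph of a graph with a $c$-clique-colorable $t$-track layout. Then $\tn(G)\le(c+2)t$.
\end{lemma}

\begin{proof}
Fix such a supergraph and layout for every bag. For a non-root bag $B$, choose a maximal clique $C_B$ in the supergraph of its parent that contains all neighbors of $B$ in the parent. We label the bags by words over $\{1,\dots,c\}$. The root gets the empty word. If $C_B$ belongs to the $j$-th nicely ordered sequence, then $B$ gets the word of its parent followed by $j$. Bags with the same word are ordered recursively: first by their parents, then by the place of $C_B$ in its sequence, and then arbitrarily.

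The words form a rooted tree in which every node has $c$ children. Color this tree from the root down with $c+2$ colors, so that words at distance one or two get different colors. Consider the free group with a generator $x_{\alpha\beta}$ for every two colors $\alpha<\beta$, and put $x_{\beta\alpha}=x_{\alpha\beta}^{-1}$. Define a map $\varphi$ from words to the group by sending the empty word to the identity and requiring
\begin{equation}
\label{eq:phi}
\varphi(w')=\varphi(w)\,x_{\alpha\beta}\quad\text{for adjacent words $w,w'$ of colors $\alpha,\beta$.}
\end{equation}
The product of generators along a path from the root is reduced, because words at distance two have different colors. It determines the colors on the path, and hence the path. So $\varphi$ is injective.

The track of a vertex $v$ in a bag $B$ with word $w$ is the pair formed by the color of $w$ and the track of $v$ in the layout of $B$. Adjacent vertices get different tracks. We order each track by $\varphi(w)$, then by $B$, and then as in the layout of $B$.

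Suppose that $(u,v)$ and $(u',v')$ form an X-crossing, with $u<u'$ and $v'<v$. If the two tracks involved have the same color, then both edges are intra-bag edges. This is impossible, as distinct bags are ordered alike on the two tracks and the layout of a bag has no X-crossing. Hence both are inter-bag edges. If $u$ and $u'$ have different words, then \eqref{eq:phi} gives $v<v'$. So they have the same word, and by \eqref{eq:phi} so do $v$ and $v'$. By symmetry, we may assume that the word of $u$ is the shorter one.

Let $B$ and $B'$ be the bags of $v$ and $v'$. If $u$ and $u'$ lie in different bags, then $B$ precedes $B'$. Otherwise $u\in C_B$ and $u'\in C_{B'}$ are distinct vertices on one track of one layout. Then $C_B$ comes strictly before $C_{B'}$, and again $B$ precedes $B'$. In both cases $v<v'$, a contradiction.
\end{proof}

\begin{theorem}
\label{thm:tw}
Every planar $3$-tree has a $20$-track layout, and every series-parallel graph has a $12$-track layout.
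\end{theorem}

\begin{proof}
Take the tree-partition of Lemma~\ref{lm:tpart}. In a $2$-tree, every bag induces a tree. In a planar $3$-tree, every bag induces an outerplanar graph, since contracting the earlier layers yields a vertex adjacent to the whole bag. By Lemma~\ref{lm:base}, we can apply Lemma~\ref{lm:free} with $c=2$ and with $t=3$ or $t=5$, respectively.
\end{proof}

\section{General Planar Graphs}

We now prove that the largest track number of a planar graph lies between $10$ and $38$.

\subsection{An Upper Bound}
\label{sect:upper}

By adding edges, we may assume that the planar graph $G$ is connected. The construction has an integer parameter $\kappa\ge0$. We take $\kappa=2$ for track layouts and $\kappa=0$ for queue layouts.

Let $X$ be a set of vertices such that $G[X]$ and $G-X$ are both nonempty and connected, and let $g\colon N(X)\to\Z$. We call $(X,g)$ a \df{region} if there is a Lipschitz function $\lambda\colon X\to\Z$ with
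\[
\lambda(w)-g(b)\in\{0,1\}\quad\text{for every edge $(b,w)$ with $b\in N(X)$ and $w\in X$.}
\]
A vertex of $X$ is \df{outer} if it has a neighbor in $N(X)$.

One should think of $X$ as a part of $G$ that remains to be laid out, and of $g$ as the heights already given to its neighbors. The next lemma removes from $X$ a set $S$ that contains all outer vertices and leaves only regions behind. The set consists of a sequence of sheets. Heights decrease as we pass through an even sheet and increase as we pass through an odd one, which keeps the heights of outer vertices close to $g$.

\begin{lemma}
\label{lm:sheets}
For every region $(X,g)$ there are a set $S\subseteq X$ containing all outer vertices and functions $s\colon S\to\Z_{\ge0}$ and $h\colon S\to\Z$ with the properties below. Here a \df{sheet} is the set of vertices with a given value of $s$, a \df{row} is the set of vertices with given values of $s$ and $h$, and a \df{pocket} is the vertex set of a component of $G[X\setminus S]$.
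\begin{enumerate}[\bf(a)]
\item For every edge $(b,w)$ with $b\in N(X)$ and $w\in S$, the difference $h(w)-g(b)$ lies in $\{-\kappa,\dots,1\}$ if $s(w)$ is even, and in $\{0,1\}$ if $s(w)$ is odd.
\item Every edge $(u,v)$ of $G[S]$ with $s(u)\le s(v)$ satisfies one of the following:
\begin{itemize}
\item $s(v)=s(u)$ and $|h(v)-h(u)|\le1$;
\item $s(v)=s(u)+1$, $s(u)$ is even, and $h(v)-h(u)\in\{\kappa,\kappa+1\}$;
\item $s(v)=s(u)+1$, $s(u)$ is odd, and $h(v)-h(u)\in\{-1,0\}$.
\end{itemize}
\item The edges of $G[S]$ that join different rows can be oriented acyclically so that no directed path meets a row twice, the resulting digraph on $S$ has exactly one source, and the source and all sinks are outer.
\item For every pocket $Q$, the set $N(Q)$ lies in one sheet, and $(Q,h|_{N(Q)})$ is a region.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Two potentials.}
For $v\in X$, let
\[
f_0(v)=\min_{(b,w)}\big(g(b)+1+\dist_X(w,v)\big),\qquad
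f_1(v)=\min_{(b,w)}\big(-g(b)+\dist_X(w,v)\big),
\]
where $(b,w)$ ranges over the edges with $b\in N(X)$ and $w\in X$. Both functions are Lipschitz. For each of them, every non-outer vertex has a neighbor in $X$ at which the function is smaller by one. If $\lambda$ is as in the definition of a region, then $\lambda\le f_0$ and $-\lambda\le f_1$. Hence
\begin{equation}
\label{eq:sum}
f_0+f_1\ge0 .
\end{equation}
For even $i$, put $f_i=f_0$ and $\kappa_i=\kappa$. For odd $i$, put $f_i=f_1$ and $\kappa_i=0$.

\smallskip\noindent\emph{A partition of $X$.}
Fix an outer vertex $r$, and let $X_0=X$ and $F_0=\{r\}$. As long as $X_i\ne\emptyset$, define
\begin{align*}
c_i(v)&=\max_{u\in F_i}\big(f_i(u)-\dist_{X_i}(u,v)\big)\qquad\text{for }v\in X_i,\\
W_i&=\{v\in X_i : c_i(v)+f_{i+1}(v)\ge-\kappa_i\},\\
X_{i+1}&=X_i\setminus W_i,\\
F_{i+1}&=\{v\in X_{i+1} : v\text{ has a neighbor in }X\setminus X_{i+1}\}.
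\end{align*}
Since $G[X]$ is connected, every component of $G[X_i]$ meets $F_i$. So $c_i$ is finite and Lipschitz on $X_i$. Since $f_i$ is Lipschitz, we have $c_i\le f_i$, with equality on $F_i$. By \eqref{eq:sum},
\begin{equation}
\label{eq:tight}
F_i\subseteq\{v\in X_i : c_i(v)=f_i(v)\}\subseteq W_i .
\end{equation}
Thus the sets $W_0,W_1,\dots$ are nonempty and partition $X$. Moreover, an edge of $G[X]$ either lies inside some $W_i$ or joins $W_i$ to $F_{i+1}\subseteq W_{i+1}$. We need two further facts.

\begin{enumerate}[(F1)]
\item \emph{Every $v\in W_i\setminus F_i$ has a neighbor $u\in W_i$ with $c_i(u)=c_i(v)+1$.}

Let $u$ follow $v$ on a shortest path in $G[X_i]$ to a vertex of $F_i$ that attains the maximum defining $c_i(v)$. Then $c_i(u)=c_i(v)+1$. As $f_{i+1}(u)\ge f_{i+1}(v)-1$, we have $u\in W_i$.

\item \emph{If $v\in X_i$ has a neighbor $u\in X$ with $f_i(u)=f_i(v)-1$, then $u\in X_i$.}

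This is trivial for $i=0$. For $i\ge1$, we have $u\in X_{i-1}$, because edges join only equal or consecutive parts. Therefore
$c_{i-1}(u)+f_i(u)\le c_{i-1}(v)+f_i(v)<-\kappa_{i-1}$, and so $u\notin W_{i-1}$.
\end{enumerate}

\noindent\emph{The sheets.}
Call a vertex of $W_i$ an \df{exit} if it is outer or has a neighbor in $W_{i+1}$. Let $S_i$ be the set of vertices from which an exit can be reached by a path in $G[W_i]$, possibly of length zero, along which $c_i$ decreases by one at every step. Let $S=\bigcup_i S_i$, and put
\[
s(v)=i,\qquad h(v)=(-1)^i c_i(v)\qquad\text{for }v\in S_i .
\]
Every outer vertex is an exit, and so belongs to $S$.

We claim that $F_i\subseteq S_i$. From any $v\in F_i$, there is a path in $G[X]$ to an outer vertex along which $f_i$ decreases by one at every step. By (F2), the path stays in $X_i$. Since $c_i(v)=f_i(v)$, $c_i\le f_i$, and $c_i$ is Lipschitz, we have $c_i=f_i$ on the whole path. By \eqref{eq:tight}, the path lies in $W_i$, which proves the claim. In particular, both ends of every edge between $W_i$ and $W_{i+1}$ belong to $S$.

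\smallskip\noindent\emph{Proof of (a).}
Let $w\in S_i$ be adjacent to $b\in N(X)$. We have $-\kappa_i-f_{i+1}(w)\le c_i(w)\le f_i(w)$, as well as $f_0(w)\le g(b)+1$ and $f_1(w)\le-g(b)$. For even $i$, this gives $g(b)-\kappa\le c_i(w)\le g(b)+1$. For odd $i$, it gives $g(b)\le-c_i(w)\le g(b)+1$.

\smallskip\noindent\emph{Proof of (b).}
For an edge inside a sheet, the claim holds because $c_i$ is Lipschitz. Any other edge joins some $u\in W_i$ to some $v\in F_{i+1}$, and $c_{i+1}(v)=f_{i+1}(v)$. As $u\in W_i$ and $v\in X_i\setminus W_i$,
\[
-\kappa_i-1\le c_i(u)+f_{i+1}(u)-1\le c_i(u)+c_{i+1}(v)\le c_i(v)+1+f_{i+1}(v)\le-\kappa_i .
\]
The middle term equals $h(u)-h(v)$ for even $i$, and $h(v)-h(u)$ for odd $i$.

\smallskip\noindent\emph{Proof of (c).}
Orient an edge between two rows of $S_i$ towards the smaller value of $c_i$, and an edge between $S_i$ and $S_{i+1}$ towards $S_{i+1}$. The pair $(i,-c_i)$ increases lexicographically along every arc. So the digraph is acyclic, and no directed path meets a row twice. A vertex of $S_i\setminus F_i$ has an incoming arc from the neighbor given by (F1), which belongs to $S_i$ by the definition of $S_i$. For $i\ge1$, a vertex of $F_i$ has an incoming arc from $S_{i-1}$. Hence $r$ is the only source. A vertex of $S_i$ that is not an exit has an outgoing arc within $S_i$, and an exit that is not outer has an outgoing arc to $S_{i+1}$. Hence all sinks are outer.

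\smallskip\noindent\emph{Proof of (d).}
The set $S$ contains all outer vertices and both ends of all edges between different parts $W_i$. So a pocket $Q$ lies in one part $W_i$, and $N(Q)\subseteq S_i$. By (c), every vertex of $S$ is joined within $S$ to an outer vertex, and every pocket has a neighbor in $S$. As $G-X$ is connected, so is $G-Q$.

Consider an edge $(u,v)$ with $u\in S_i$ and $v\in Q$. We have $c_i(v)\ne c_i(u)+1$, since otherwise $v\in S_i$. Thus $c_i(v)-c_i(u)\in\{-1,0\}$. The Lipschitz function required for $(Q,h|_{N(Q)})$ is therefore $c_i+1$ if $i$ is even, and $-c_i$ if $i$ is odd.
\end{proof}

Planarity enters only in the next lemma, which orders the rows and the pockets. It shows in particular that every sheet induces a weakly leveled planar graph in the sense of Bannister et al.~\cite{BDDEW19}. The argument is close to their construction of layered path decompositions of leveled planar graphs.

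\begin{lemma}
\label{lm:rows}
In Lemma~\ref{lm:sheets}, the vertices of each row can be given distinct \df{positions} $p(v)=1,2,\dots$, and the pockets can be linearly ordered, so that the following holds.
\begin{enumerate}[\bf(a)]
\item Adjacent vertices of one row have consecutive positions.
\item Let $(u,v)$ and $(u',v')$ be edges with $u,u'$ in one row and $v,v'$ in another row. If $p(u)<p(u')$, then $p(v)\le p(v')$.
\item Let $Q,Q'$ be pockets, $u\in N(Q)$, and $u'\in N(Q')$. If $s(u)<s(u')$, or if $u$ and $u'$ lie in one row and $p(u')\ge p(u)+2$, then $Q$ strictly precedes $Q'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Contract the connected graph $G-X$ to a vertex $\omega$, remove loops and parallel edges, and embed the result in the plane. Let $r$ be the source in Lemma~\ref{lm:sheets}(c). Double the edge $(r,\omega)$ so that its two copies bound a face, and make this face the outer one. Let $\Gamma$ be the plane digraph on $S\cup\{\omega\}$ formed by the arcs of Lemma~\ref{lm:sheets}(c) and by all edges at $\omega$, directed towards $\omega$. Then $\Gamma$ is a planar $st$-graph with source $r$ and sink $\omega$. Every pocket, and every edge inside a row, is drawn in an inner face of $\Gamma$.

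Apply Lemma~\ref{lm:sweep} to $\Gamma$. No path $P_j$ meets a row twice, so the intervals $I(v)$ of the vertices of a row are pairwise disjoint. Number the vertices of each row in the order of their intervals. The two edges in (b) are arcs of $\Gamma$, so they lie on some paths $P_j$ and $P_{j'}$. Now $p(u)<p(u')$ implies $j<j'$, which implies $p(v)\le p(v')$. This proves (b).

Next, let $u$ and $u'$ lie in one row with $p(u')\ge p(u)+2$. Suppose that $u$ is on the boundary of $\Phi_j$ and $u'$ is on the boundary of $\Phi_{j'}$. Another interval of the row lies between $I(u)$ and $I(u')$, so
\[
j\le\max I(u)+1<\min I(u')\le j' .
\]
In particular, $u$ and $u'$ share no inner face, which proves (a). Order the pockets first by the index of the sheet containing their neighbors, then by the index of the face containing them, and then arbitrarily. The neighbors of a pocket lie on the boundary of its face, so (c) follows.
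\end{proof}

We now apply the two lemmas recursively. The root bag is a single vertex $v_0$, with $s(v_0)=h(v_0)=0$ and $p(v_0)=1$. Its pockets are the components of $G-v_0$, in any order; they are regions, as witnessed by $\lambda=0$. For every pocket $Q$ of a bag, we apply Lemmas~\ref{lm:sheets} and~\ref{lm:rows} to $(Q,h|_{N(Q)})$ and make the resulting set $S$ a child of that bag. Since $S$ contains all outer vertices of $Q$, the bags form a tree-partition of $G$.

Let $B(v)$ be the bag of a vertex $v$, and let $d(v)$ be the depth of this bag. Sheets and rows are always understood within one bag. Bags of equal depth are ordered recursively, first by their parents and then by the order of their pockets. An edge with both ends in one row is a \df{row edge}.

\begin{lemma}
\label{lm:order}
Let $H\colon V(G)\to\Z$ be such that two vertices of one sheet have equal values of $H$ if and only if they have equal values of $h$. Let $\prec$ be the order of $V(G)$ given lexicographically by
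\[
\big(d(v),\,H(v),\,B(v),\,s(v),\,p(v)\big).
\]
Then every row edge joins consecutive vertices of $\prec$. Furthermore, let $(u,v)$ and $(u',v')$ be edges that are not row edges, with $H(v)-H(u)=H(v')-H(u')$. Suppose that either
\begin{enumerate}[(i)]
\item both are intra-bag edges and $s(v)-s(u)=s(v')-s(u')$, or
\item both lead from a parent bag to a child bag and $p(u)\equiv p(u')\pmod 2$.
\end{enumerate}
Then $u\prec u'$ implies $v\preceq v'$.
\end{lemma}

\begin{proof}
The first four coordinates determine the row, so the first claim is Lemma~\ref{lm:rows}(a). For the second claim, note that the pair $(d,H)$ changes by the same amount along both edges. If this pair differs at $u$ and $u'$, then $v\prec v'$. So assume that it agrees at $u$ and $u'$, and hence at $v$ and $v'$. Three cases remain.
\begin{itemize}
\item $B(u)$ precedes $B(u')$. Then $B(v)$ precedes $B(v')$, both in (i) and in (ii).
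\item $B(u)=B(u')$ and $s(u)<s(u')$. In (i), we get $s(v)<s(v')$. In (ii), $B(v)$ precedes $B(v')$ by Lemma~\ref{lm:rows}(c).
\item $u$ and $u'$ lie in one row and $p(u)<p(u')$. In (i), $v$ and $v'$ lie together in another row, and $p(v)\le p(v')$ by Lemma~\ref{lm:rows}(b). In (ii), we have $p(u')\ge p(u)+2$, so $B(v)$ precedes $B(v')$ by Lemma~\ref{lm:rows}(c).\qedhere
\end{itemize}
\end{proof}

It remains to choose $H$ so that its change along an edge reveals the kind of the edge. The layout can then be wrapped, in the manner of~\cite{FLW03,DPW04}.

\begin{theorem}
\label{thm:main}
Every planar graph has a $38$-track layout.
\end{theorem}

\begin{proof}
Build the tree-partition with $\kappa=2$. Let $\pi(v)\in\{0,1\}$ be the parity of $s(v)$. By Lemma~\ref{lm:sheets}(d), all neighbors of a non-root bag $B$ in its parent $B^*$ have the same value of $\pi$; call it $\pi_B$. Define offsets by $o(\{v_0\})=0$ and $o(B)=o(B^*)-3\pi_B+8$, and let
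\[
H(v)=2h(v)-3\pi(v)+o(B(v)).
\]
This function satisfies the hypothesis of Lemma~\ref{lm:order}. If $u$ lies in the parent of $B(v)$ and is adjacent to $v$, then
\[
H(v)-H(u)=2\big(h(v)-h(u)\big)-3\pi(v)+8 .
\]
By Lemma~\ref{lm:sheets}(a) and~(b), every edge can be written as $(u,v)$ so that it appears in the following list.
\begin{center}
\begin{tabular}{lll}
\toprule
Edge $(u,v)$ & $h(v)-h(u)$ & $H(v)-H(u)$\\
\midrule
row edge & $0$ & $0$\\
between two rows of one sheet & $1$ & $2$\\
from an even sheet to the next sheet & $2,\,3$ & $1,\,3$\\
from an odd sheet to the next sheet & $-1,\,0$ & $1,\,3$\\
to an even sheet of a child bag & $-2,\,-1,\,0,\,1$ & $4,\,6,\,8,\,10$\\
to an odd sheet of a child bag & $0,\,1$ & $5,\,7$\\
\bottomrule
\end{tabular}
\end{center}
Hence $H$ changes along every edge by one of the numbers $0,\pm1,\dots,\pm8,\pm10$. These numbers are pairwise distinct modulo $19$.

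Place $v$ on track $\big(H(v)\bmod 19,\ p(v)\bmod 2\big)$, and order every track by $\prec$. This uses at most $38$ tracks. The ends of a row edge differ in the second coordinate, and the ends of any other edge differ in the first.

Consider edges $(u,v)$ and $(u',v')$ with $u,u'$ on one track and $v,v'$ on another. The differences $H(v)-H(u)$ and $H(v')-H(u')$ are congruent modulo $19$, so they have a common value $\delta$. After exchanging the two tracks if necessary, $\delta\ge0$. If $\delta=0$, then both are row edges; each joins consecutive vertices of $\prec$, so they form no X-crossing. If $\delta=2$, then each lies in a sheet. If $\delta\in\{1,3\}$, then both are intra-bag edges along which $s$ increases by one. If $\delta\ge4$, then both lead from a parent to a child, and $p(u)\equiv p(u')\pmod2$. In the last three cases, Lemma~\ref{lm:order} excludes an X-crossing.
\end{proof}

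\subsection{A Lower Bound}
\label{sect:lower}

As in~\cite{DMW05,DPW04}, we use the fact that the middle one of three vertices with a common neighbor, all three on one track, has no other neighbor on the track of the common neighbor. We apply this to three copies of a whole subgraph, which reduces the problem to one about colorings.

Let $M$ be the following infinite graph. Start with one edge. In every round, for each edge $(a,b)$ not yet treated, add two adjacent vertices $x,y$ and join both to $a$ and $b$. We call $x,y$ the \df{children} of the edge, and we call $(a,b;x,y)$ a \df{block}; the order within each of the two pairs is irrelevant. The set $D(a,b)$ of \df{descendants} of $(a,b)$ consists of $x$, $y$, and the descendants of the five new edges. Let $M_n$ be the graph obtained after $n$ rounds.

A proper coloring $\chi$ of $M$ or $M_n$ is \df{good} if the following holds for every edge $(a,b)$.
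\begin{itemize}
\item[$(*)$] Let $e,e'\in D(a,b)$ have the same color and a common neighbor in $D(a,b)$. If $e$ is adjacent to $v\in\{a,b\}$, then no neighbor of $e'$ in $D(a,b)$ has color $\chi(v)$.
\end{itemize}
The case $e=e'$ is allowed, and it yields the following.
\begin{itemize}
\item[$(**)$] If $x$ is a child of $(a,b)$, then no neighbor of $x$ in $D(a,b)$ has color $\chi(a)$ or $\chi(b)$.
\end{itemize}

\begin{lemma}
\label{lm:good}
If every finite planar graph of treewidth at most $3$ has a $t$-track layout, then $M$ has a good coloring with at most $t$ colors.
\end{lemma}

\begin{proof}
We define graphs $J_n$ with two adjacent \df{terminals} $a,b$, and we put $N_n=2t^{|V(J_n)|}+1$. The graph $J_1$ is the complete graph on $a,b,x,y$. To get $J_{n+1}$, take $J_1$ and glue $N_n$ copies of $J_n$, along their terminal edges, to each of the five edges other than $(a,b)$. Let $G_n$ consist of $N_n$ copies of $J_n$ glued along their terminal edges. Gluing along edges preserves planarity and treewidth at most $3$, so $G_n$ has a $t$-track layout.

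Among the $N_n$ copies of $J_n$, there are three in which corresponding vertices lie on the same track. Write $v_1,v_2,v_3$ for the three copies of a non-terminal vertex $v$, numbered so that $x_1<x_2<x_3$. The copies of an edge between non-terminals are three disjoint edges joining the same two tracks, and the non-terminals induce a connected graph. Hence $v_1<v_2<v_3$ for every non-terminal $v$. Select the middle copy, and repeat the selection at each of the five new edges of its initial $K_4$, and so on. The selected copies of $K_4$ form $M_n$. We color its vertices by their tracks.

To check $(*)$ for an edge $(a,b)$, note that $D(a,b)$ lies in the middle copy selected at that edge. Write $e=e_2$, and let $m_2\in D(a,b)$ be a common neighbor of $e$ and $e'$. The disjoint edges $(m_1,e_1)$, $(m_2,e')$, $(m_3,e_3)$ join the same two tracks, so $e_1<e'<e_3$. Both $e_1$ and $e_3$ are adjacent to $v$. An edge from $e'$ to a vertex other than $v$ on the track of $v$ would therefore cross $(e_1,v)$ or $(e_3,v)$.

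Thus every $M_n$ has a good $t$-coloring. Good colorings of $M_{n+1}$ restrict to good colorings of $M_n$, so K\H{o}nig's infinity lemma gives one for $M$.
\end{proof}

\begin{lemma}
\label{lm:ten}
Every good coloring of $M$ uses at least $10$ colors.
\end{lemma}

\begin{proof}
For an edge $(a,b)$, let $C(a,b)$ be the set of neighbors of $a$ in $D(a,b)$. Every vertex of $C(a,b)$ is a child of an edge $(a,w)$ with $w\in C(a,b)\cup\{b\}$. Suppose that $\chi$ is a good coloring with a palette of nine colors.

\smallskip\noindent\emph{Step 1: every set $C(a,b)$ contains at least five colors.}
Take $w\in C(a,b)$ and the blocks $(a,w;x,y)$ and $(a,x;x',y')$. By $(**)$, neither $x'$ nor $y'$ has color $\chi(w)$. If neither has color $\chi(y)$, then $w,x,y,x',y'$ have five different colors. Otherwise, say $\chi(x')=\chi(y)$, and take the block $(a,x';x'',y'')$. The vertices $x''$ and $y''$ avoid $\chi(x)$ by $(**)$. They avoid $\chi(w)$ by $(*)$ for the edge $(a,w)$, with $e=y$, $e'=x'$, and common neighbor $x$. So $w,x,x',x'',y''$ have five different colors. All these vertices belong to $C(a,b)$.

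\smallskip\noindent\emph{Step 2: for every block $(a,b;x,y)$, the set $C(x,y)$ contains exactly the five colors that do not occur in the block.}
By $(**)$, the neighbors of $x$ in $D(a,b)$ avoid the colors of $a$, $b$, and $x$. By Step~1, it suffices to show that no $z\in C(x,y)$ has color $\chi(y)$. Suppose that such a vertex exists, and let $(x,w;z,z')$ be the block in which it is a child. As $w$ and $z$ are adjacent neighbors of $x$ in $D(a,b)$, the colors of $a,b,x,w,z$ are pairwise different. The vertices of $C(z,z')$ avoid $\chi(z)$, and they avoid $\chi(x)$ and $\chi(w)$ by $(**)$. They also avoid $\chi(a)$ and $\chi(b)$, by $(*)$ for the edge $(a,b)$ with $e=y$ and $e'=z$. Only four colors remain for $C(z,z')$, contrary to Step~1.

\smallskip\noindent\emph{Step 3: a contradiction.}
Take blocks $(a,b;x,y)$ and $(a,x;q,q')$. Both $q$ and $q'$ avoid the colors of $a$, $b$, and $x$. One of them, say $q$, also avoids $\chi(y)$. By Step~2, some $z\in C(x,y)$ has color $\chi(q)$. Let $(x,w;z,z')$ be the block in which $z$ is a child. It consists of $x$ and three neighbors of $x$ in $D(a,b)$, so $\chi(a)$ does not occur in it. By Step~2, some vertex of $C(z,z')$ has color $\chi(a)$. This violates $(*)$ for the edge $(a,b)$, with $e=q$, $e'=z$, and common neighbor $x$.
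\end{proof}

By Lemmas~\ref{lm:good} and~\ref{lm:ten}, some planar graph of treewidth at most $3$ has no $9$-track layout. Every such graph is a subgraph of a planar $3$-tree~\cite{KV12}, which gives the following.

\begin{theorem}
\label{thm:lower}
Some planar $3$-tree has track number at least $10$.
\end{theorem}

\section{Queue Layouts of Planar Graphs}
\label{sect:queue}

In a queue layout, the edges can be classified directly, so the heights need not encode the kind of an edge. This allows us to take $\kappa=0$.

\begin{theorem}
\label{thm:queue}
Every planar graph has a $9$-queue layout.
\end{theorem}

\begin{proof}
Build the tree-partition of Section~\ref{sect:upper} with $\kappa=0$, and use the order $\prec$ of Lemma~\ref{lm:order} with $H=h$. By Lemma~\ref{lm:sheets}(a) and~(b), every edge can be written as $(u,v)$ so that it falls in one of nine classes:
\begin{itemize}
\item row edges (one class);
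\item edges inside a sheet with $h(v)-h(u)=1$ (one class);
\item intra-bag edges with $s(v)=s(u)+1$, classified by $h(v)-h(u)\in\{-1,0,1\}$ (three classes);
\item edges from a parent bag to a child bag, classified by $h(v)-h(u)\in\{0,1\}$ and by the parity of $p(u)$ (four classes).
\end{itemize}
Row edges join consecutive vertices, so no two of them are nested. In each of the other classes, either $u\prec v$ for all edges or $v\prec u$ for all edges. Two nested edges of such a class could thus be named $(u,v)$ and $(u',v')$ with $u\prec u'$ and $v'\prec v$, contrary to Lemma~\ref{lm:order}.
\end{proof}

\section{Conclusions and Open Problems}
\label{sect:open}

We narrowed the range for the largest track number of a planar graph from $[8,225]$ to $[10,38]$, and we have no reason to believe that either end is exact. In the proof of Theorem~\ref{thm:main}, twelve of the nineteen residues are spent on inter-bag edges, so these edges are a natural place to look for savings.

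\begin{open}
Determine the largest track number of a planar graph. Is it attained by a planar $3$-tree?
\end{open}

Some planar $3$-trees need four queues, and five suffice for all of them~\cite{ABGKP20}. Together with Theorem~\ref{thm:queue}, this leaves six candidates for planar graphs.

\begin{open}
Which of the numbers $4,\dots,9$ is the largest queue number of a planar graph?
\end{open}

Finally, the proof of Lemma~\ref{lm:sheets} is valid in every connected graph. A substitute for Lemma~\ref{lm:rows} might therefore improve the bounds that product structure gives for other classes~\cite{BDHK26}.

\begin{open}
Extend the decomposition of Section~\ref{sect:upper} to $1$-planar graphs and to graphs of bounded genus.
\end{open}

\end{document}
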